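\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vp}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cat}{{}^\frown}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Weavings and complemented subspaces of $L_p$]{Weavings and the complemented subspaces of $L_p$ for $0<p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L_p[0,1]$ is not prime for any $0<p<1$, which solves a problem of Kalton. We weave two unconditional bases of $\ell_p$, indexed by a tree, into a redundant Schauder frame whose Gram matrix is triangular with ones on the diagonal. This gives a nonzero strictly triangular projection on $\ell_p$. When it acts on families of functions adapted to a filtration, its range is a complemented subspace $Z_p$ of $L_p$ which is not isomorphic to $L_p$. We also show that $Z_p$ is not isomorphic to any quasi-Banach lattice. Together with a uniqueness theorem of Kalton, this completes the classification: up to isomorphism, $L_p$ has exactly two nonzero complemented subspaces.
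\end{abstract}

\maketitle

\section{Introduction}

A basic problem about any classical space is to list its complemented subspaces. The answer is simplest when the space has the following property.

\begin{defin}
An infinite dimensional quasi-Banach space $X$ is called {\em prime} if every infinite dimensional complemented subspace of $X$ is isomorphic to $X$.
\end{defin}

Pe\l czy\'nski \cite{P} proved that $\ell_p$ is prime for $1\leq p<\infty$, and Stiles \cite{S} did the same for $0<p<1$. The function space $L_p=L_p[0,1]$ is not prime for $1\leq p<\infty$, $p\neq2$, as it contains a complemented copy of $\ell_p$. For $1<p<\infty$, $p\neq 2$, it even has uncountably many mutually non-isomorphic complemented subspaces \cite{BRS}.

These examples have no counterpart when $0<p<1$. In that range $L_p$ has no nonzero continuous linear functional \cite{D}. Hence $\ell_p$ is not complemented in $L_p$, and every nonzero complemented subspace is infinite dimensional. Kalton \cite{K78} showed that every operator on $L_p$ is a sum of countably many weighted composition operators. He also showed that $L_p$ is {\em primary}, that is, one summand in any decomposition $L_p=X\oplus Y$ is isomorphic to $L_p$. He later proved that there is room for at most one other summand.

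\begin{thm}\cite{K81}\label{T:Kalton}
Let $0<p<1$. Any two nonzero complemented subspaces of $L_p$ which are not isomorphic to $L_p$ are isomorphic to each other.
\end{thm}

Whether such a subspace exists, or equivalently whether $L_p$ fails to be prime, was left open (see also the survey \cite{K03}). To our knowledge, Theorem \ref{T:Kalton} is the strongest previous result on this problem. We show that the subspace exists and give a formula for it.

\begin{thm}\label{T:main}
Let $0<p<1$. Then $L_p$ is not prime. More precisely, $L_p$ has a complemented subspace $Z_p$ with the following properties.
\begin{enumerate}[(i)]
\item $Z_p$ contains an isometric copy of $L_p$.
\item No nonzero complemented subspace of $Z_p$ is isomorphic to a quasi-Banach lattice. In particular, $Z_p$ is not isomorphic to $L_p$.
\item Every nonzero complemented subspace of $L_p$ is isomorphic to exactly one of $L_p$ and $Z_p$.
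\end{enumerate}
\end{thm}

Theorem \ref{T:Kalton} is needed only for part (iii). Part (ii) may be compared with \cite{HMST}, where a nonseparable complemented subspace of a Banach lattice is shown not to be isomorphic to any Banach lattice.

Our construction can be described in terms of weaving. This notion was introduced for Hilbert space frames in \cite{BCGLL}, and Casazza, Freeman, and Lynch \cite{CFL} developed it for Schauder bases and Schauder frames. We need the following versions of their definitions.

\begin{defin}
Let $X$ be a quasi-Banach space and let $J$ be a countable set. A {\em weaving} of two families $(x^0_t)_{t\in J}$ and $(x^1_t)_{t\in J}$ in $X$ is a family $(x_t^{\sigma(t)})_{t\in J}$, where $\sigma\in\{0,1\}^J$. A family $(x_t,\varphi_t)_{t\in J}$ in $X\times X^*$ is an {\em unconditional Schauder frame} for $X$ if $x=\sum_{t\in J}\varphi_t(x)x_t$ with unconditional convergence for all $x\in X$.
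\end{defin}

Similar weavings appear in Examples 3.4 and 3.5 of \cite{CFL}. There, the unit vector basis of $\ell_1$ is altered inside disjoint pairs of coordinates in two staggered ways. Each alteration is again an unconditional basis. The alternating weaving, however, links all of the pairs into one infinite chain, and it can be conditional or fail to be a basis. We do the same on an infinitely branching tree. The resulting weaving is a redundant unconditional Schauder frame for $\ell_p$. Nevertheless, for a suitable linear order on the tree, its Gram matrix is triangular with ones on the diagonal. The identity minus the Gram matrix is then a nonzero projection which is strictly triangular. On Hilbert space, nonzero triangular idempotents with zero diagonal go back to Larson's work on similarity of nests \cite{La}. Our construction is elementary and does not use that work.

A triangular matrix acts on families of functions which are adapted to a filtration, and such families form a copy of $L_p$. This gives the space $Z_p$. We distinguish it from $L_p$ by the following property.

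\begin{defin}
A quasi-Banach space $X$ is called {\em thin} if for all $\vp>0$ there are finitely many operators $T_1,\dots,T_m$ on $X$ such that
$$
\sum_{j=1}^m T_j=I\quad\textrm{ and }\quad\sum_{j=1}^m\|T_j\|<\vp .
$$
\end{defin}

Thinness passes to every space which is isomorphic to a complemented subspace. Indeed, if $A:Y\rightarrow X$ and $B:X\rightarrow Y$ are operators with $BA=I$, then $I=\sum_j BT_jA$ and $\sum_j\|BT_jA\|\leq\vp\|A\|\|B\|$.

We construct the weaving in Section \ref{S:tree}. In Section \ref{S:adapted} we define $Z_p$ and prove that it is thin. In Section \ref{S:diagonal} we prove that $L_p$ is not thin, which already solves the problem. Section \ref{S:lattice} treats lattices, and Section \ref{S:class} contains the classification.

Throughout, $0<p<1$ is fixed, operators are linear and bounded, and $\cL(X)$ is the space of operators on $X$ with the operator quasi-norm. We frequently use that $\|f+g\|_p^p\leq\|f\|_p^p+\|g\|_p^p$. Scalars are real, although Sections \ref{S:tree}, \ref{S:adapted}, and \ref{S:diagonal} apply without change to complex scalars. We refer to \cite{KPR} and \cite{K03} for quasi-Banach spaces, and to \cite{AB} for vector lattices.

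\section{Weaving bases on a tree}\label{S:tree}

If $J$ is countable and $(y_t)_{t\in J}$ is a bounded family in $\ell_p(J)$, then $e_t\mapsto y_t$ extends to an operator on $\ell_p(J)$ with norm $\sup_t\|y_t\|_p$. All operators in this section are defined in this way. We start with a weighted form of \cite[Example 3.4]{CFL}, which shows why a single chain is not enough.

\begin{ex}\label{E:chain}
Let $(e_n)_{n=0}^\infty$ be the unit vector basis of $\ell_p$. The sequences
$$
(e_0,\ e_1-2e_0,\ e_2,\ e_3-2e_2,\ \dots)\quad\textrm{and}\quad(e_0,\ e_1,\ e_2-2e_1,\ e_3,\ \dots)
$$
are unconditional bases. One of their weavings is given by $d_0=e_0$ and $d_n=e_n-2e_{n-1}$ for $n\geq1$. It is redundant, and for all $n$ we have two expansions
$$
e_n=\sum_{k=0}^n 2^{n-k}d_k=-\sum_{k=n+1}^\infty 2^{n-k}d_k .
$$
The first is triangular and has coefficient $1$ at $d_n$, but its coefficients are not bounded uniformly in $n$. The second has uniformly bounded coefficients in $\ell_p$, but it moves along the chain in the direction opposite to the vectors $d_n$.
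\end{ex}

On a tree we can obtain both properties at once by running the second expansion along a neighboring branch. Let $\cT$ be the set of finite sequences of positive integers, including the empty sequence $\emptyset$. We write $|t|$ for the length of $t$, $t\cat w$ for the concatenation of $t$ and $w$, and $1^k$ for the sequence of $k$ ones. For $t=(t_1,\dots,t_k)\neq\emptyset$, the parent and the next sibling of $t$ are
$$
t^-=(t_1,\dots,t_{k-1})\quad\textrm{ and }\quad t^+=(t_1,\dots,t_{k-1},t_k+1).
$$
We give $\cT$ the Kleene--Brouwer order. That is, $s<t$ if $s$ is a proper extension of $t$, or if $s_i<t_i$ at the first position $i$ where both sequences are defined and differ. This is a linear order, and
\begin{equation}\label{E:order}
t<t^-\quad\textrm{ and }\quad t<t^+\cat w\qquad\textrm{ for all }t\neq\emptyset\textrm{ and }w\in\cT .
\end{equation}

Let $(e_t)_{t\in\cT}$ be the unit vector basis of $\ell_p(\cT)$, with biorthogonal functionals $(e_t^*)_{t\in\cT}$. For $i\in\{0,1\}$ we let
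$$
x_t^i=\begin{cases} e_t-2e_{t^-} &\textrm{if }t\neq\emptyset\textrm{ and }|t|\equiv i \pmod 2,\\ e_t&\textrm{otherwise.}\end{cases}
$$
The operator $N_i$ defined by $N_ie_t=e_t-x_t^i$ satisfies $N_i^2=0$, because $|t|$ and $|t^-|$ have opposite parity. Thus $I-N_i$ is invertible, and $(x_t^i)_{t\in\cT}$ is a basis which is equivalent to $(e_t)_{t\in\cT}$. We weave these two bases by letting $\sigma(t)$ be the parity of $|t|$. The weaving $d_t=x_t^{\sigma(t)}$ is given by
$$
d_\emptyset=e_\emptyset\quad\textrm{ and }\quad d_t=e_t-2e_{t^-}\ \textrm{ for }t\neq\emptyset .
$$
Let $D$ be the operator on $\ell_p(\cT)$ with $De_t=d_t$. In coordinates,
\begin{equation}\label{E:D}
e_t^*(Dx)=x_t-2\sum_{n=1}^\infty x_{t\cat n}\qquad\textrm{for all }x\in\ell_p(\cT)\textrm{ and }t\in\cT.
\end{equation}
For $t\in\cT$ we set
$$
u_t=\sum_{k=0}^\infty 2^{-k}e_{t\cat 1^k},\qquad\textrm{so that}\qquad\|u_t\|_p^p=\frac{1}{1-2^{-p}} .
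$$
We define an operator $R$ on $\ell_p(\cT)$ by
$$
Re_\emptyset=e_\emptyset\quad\textrm{ and }\quad Re_t=e_t-u_{t^+}\ \textrm{ for }t\neq\emptyset .
$$

\begin{lem}\label{L:inverse}
We have that $Du_\emptyset=0$ and $Du_t=-2e_{t^-}$ for all $t\neq\emptyset$. Furthermore, $DR=I$.
\end{lem}

\begin{proof}
For each $t\in\cT$, the following series telescopes:
$$
Du_t=d_t+\sum_{k=1}^\infty\big(2^{-k}e_{t\cat1^k}-2^{-(k-1)}e_{t\cat1^{k-1}}\big)=d_t-e_t .
$$
This proves the first two claims. If $t\neq\emptyset$ then $t$ and $t^+$ have the same parent, and hence
$$
DRe_t=d_t-Du_{t^+}=(e_t-2e_{t^-})+2e_{t^-}=e_t .
$$
As $DRe_\emptyset=e_\emptyset$ as well, we have that $DR=I$.
\end{proof}

Let $\varphi_t=e_t^*\circ R$. By Lemma \ref{L:inverse}, $x=DRx=\sum_t\varphi_t(x)d_t$ for all $x\in\ell_p(\cT)$. Thus $(d_t,\varphi_t)_{t\in\cT}$ is an unconditional Schauder frame, and its Gram matrix $(\varphi_s(d_t))_{s,t\in\cT}$ is the matrix of $RD$. The next theorem says that this matrix is triangular with ones on the diagonal, although the frame is not a basis.

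\begin{thm}\label{T:triangular}
The operator $P=I-RD$ is a nonzero projection of $\ell_p(\cT)$ onto $\ker D$, and
\begin{equation}\label{E:strict}
e_s^*(Pe_t)=0\qquad\textrm{whenever }s\leq t .
\end{equation}
\end{thm}

\begin{proof}
As $DR=I$, we have that $DP=0$. Also, $Px=x$ for all $x\in\ker D$. Hence $P$ is a projection onto $\ker D$, and it is nonzero because $u_\emptyset\in\ker D$. The definitions of $D$ and $R$ give that
$$
Pe_t=\begin{cases}
0&\textrm{if }t=\emptyset,\\
u_{t^+}+2e_\emptyset&\textrm{if }|t|=1,\\
u_{t^+}+2e_{t^-}-2u_{(t^-)^+}&\textrm{if }|t|\geq2 .
\end{cases}
$$
By \eqref{E:order}, every index in the support of $u_{t^+}$ is greater than $t$, and $t^->t$. Likewise, every index in the support of $u_{(t^-)^+}$ is greater than $t^-$, and hence greater than $t$. This proves \eqref{E:strict}.
\end{proof}

Note that no such projection exists on a well ordered index set. There, a nonzero vector $x=Px$ would have a first nonzero coordinate, which \eqref{E:strict} rules out. In our order, the support of $u_\emptyset$ is the infinite decreasing sequence $\emptyset>1^1>1^2>\cdots$.

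\section{A thin complemented subspace of $L_p$}\label{S:adapted}

Let $\Omega=[0,1]^{\cT}$ with the product of the Lebesgue measures, and let $(\xi_t)_{t\in\cT}$ be the coordinate functions. For $t\in\cT$, let $\cF_t$ be the $\sigma$-algebra generated by $(\xi_s)_{s\leq t}$, and let $\cF_{t-}$ be the one generated by $(\xi_s)_{s<t}$. Then $\cF_s\subseteq\cF_{t-}\subseteq\cF_t$ for $s<t$, and $\xi_t$ is independent of $\cF_{t-}$. We consider the space of adapted families
$$
X_p=\Big\{f=(f_t)_{t\in\cT}\,:\,f_t\in L_p(\Omega,\cF_t)\textrm{ for all }t,\ \ \|f\|^p:=\sum_{t\in\cT}\|f_t\|_p^p<\infty\Big\}.
$$
Each $L_p(\Omega,\cF_t)$ is the $L_p$ space of a countable product of intervals, and so it is isometric to $L_p$. An $\ell_p$-sum of countably many copies of $L_p$ is isometric to $L_p$. Therefore, {\em $X_p$ is isometric to $L_p$}, and we identify the two spaces.

If $f\in X_p$ then $f(\omega)=(f_t(\omega))_{t\in\cT}$ belongs to $\ell_p(\cT)$ for almost every $\omega$, and
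\begin{equation}\label{E:fubini}
\|f\|^p=\int_\Omega\|f(\omega)\|_p^p\,d\omega .
\end{equation}
We may now define our space.

\begin{defin}\label{D:Z}
Let $Z_p$ be the subspace of all $f\in X_p$ such that
$$
f_t=2\sum_{n=1}^\infty f_{t\cat n}\quad\textrm{almost everywhere, for all }t\in\cT .
$$
\end{defin}

\begin{lem}\label{L:lift}
The formula $(\tilde Pf)(\omega)=P(f(\omega))$ defines a projection of $X_p$ onto $Z_p$ with $\|\tilde P\|\leq\|P\|$. Furthermore, if $f\in Z_p$ then $f_t$ is $\cF_{t-}$-measurable for all $t\in\cT$.
\end{lem}

\begin{proof}
Let $f\in X_p$ and $s\in\cT$. By \eqref{E:strict},
$$
(\tilde Pf)_s=\sum_{t<s}e_s^*(Pe_t)f_t ,
$$
where the series converges at every $\omega$ with $f(\omega)\in\ell_p(\cT)$. Each term is $\cF_{s-}$-measurable, and hence so is $(\tilde Pf)_s$. By \eqref{E:fubini}, $\|\tilde Pf\|\leq\|P\|\|f\|$. Thus $\tilde P$ is an operator on $X_p$, and $\tilde P^2=\tilde P$ because $P^2=P$. We have that $\tilde Pf=f$ if and only if $f(\omega)\in\ker D$ almost everywhere. By \eqref{E:D}, this means that $f\in Z_p$. The last claim follows as $f_t=(\tilde Pf)_t$ for $f\in Z_p$.
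\end{proof}

\begin{thm}\label{T:thin}
The complemented subspace $Z_p$ of $L_p$ is thin and contains an isometric copy of $L_p$.
\end{thm}

\begin{proof}
Let $m\in\N$ and partition $[0,1]$ into intervals $I_1,\dots,I_m$ of length $1/m$. For $1\leq j\leq m$ we define an operator $M_j$ on $X_p$ by
$$
(M_jf)_t=\one_{I_j}(\xi_t)\,f_t\qquad\textrm{for all }t\in\cT .
$$
The family $M_jf$ is adapted because $\xi_t$ is $\cF_t$-measurable, and $\sum_{j=1}^mM_j=I$. Let $f\in Z_p$. By Lemma \ref{L:lift}, $f_t$ is independent of $\xi_t$ for all $t$. Hence,
$$
\|M_jf\|^p=\sum_{t\in\cT}\int_\Omega\one_{I_j}(\xi_t)|f_t|^p\,d\omega=\frac1m\|f\|^p .
$$
Let $T_j:Z_p\rightarrow Z_p$ be the restriction of $\tilde PM_j$ to $Z_p$. Then $\sum_{j=1}^mT_j$ is the identity on $Z_p$, and
$$
\sum_{j=1}^m\|T_j\|\leq\|P\|\,m^{1-1/p}.
$$
The right hand side tends to $0$ as $m\rightarrow\infty$ because $p<1$. Thus, $Z_p$ is thin.

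Let $h$ be the normalization of $u_{(2)}-u_{(3)}$ in $\ell_p(\cT)$. By Lemma \ref{L:inverse}, $h\in\ker D$. Every index in the support of $h$ begins with $2$ or $3$, and so is greater than $(1)$. Therefore, for all $g\in L_p$ the family $(h_t\,g(\xi_{(1)}))_{t\in\cT}$ is adapted, belongs to $Z_p$, and has quasi-norm $\|g\|_p$. This is an isometric embedding of $L_p$ into $Z_p$.
\end{proof}

The estimate above is the one behind Day's theorem \cite{D}, where a single function is cut into $m$ pieces of equal size. The triangular projection allows us to cut all elements of $Z_p$ at once, and to do so linearly.

\section{Diagonals of operators on $L_p$}\label{S:diagonal}

We now show that the identity of $L_p$ cannot be cut in this way. The reason is that an operator on $L_p$ has a diagonal, which lies in the Banach space $L_\infty$. For $L_p[0,1]$ this is contained in Kalton's representation theorem \cite{K78}, where the diagonal is the weight attached to the identity map. We give a direct proof which works for any probability space.

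\begin{lem}\label{L:diagonal}
Let $(S,\Sigma,\mu)$ be a probability space. There exists a linear map $\Delta:\cL(L_p(\mu))\rightarrow L_\infty(\mu)$ such that $\Delta(I)=\one$ and $\|\Delta(T)\|_\infty\leq\|T\|$ for all $T$.
\end{lem}

\begin{proof}
Let $T\in\cL(L_p(\mu))$. For each finite measurable partition $\pi$ of $S$, we set
$$
g_\pi=\sum_{E\in\pi}\one_E\cdot T(\one_E).
$$
We will prove that the net $(g_\pi)$, directed by refinement, converges in $L_p(\mu)$.

For $E,F\in\Sigma$, let
$$
v(E,F)=\sup\sum_{k}\int_E|T(\one_{F_k})|^p\,d\mu ,
$$
where the supremum is over the finite measurable partitions $(F_k)$ of $F$. As $|a+b|^p\leq|a|^p+|b|^p$, these sums increase when the partition is refined. Thus the supremum is a limit along refinements, and it follows that $v$ is finitely additive in each variable. We also have that
\begin{equation}\label{E:variation}
\int_E|T(\one_F)|^p\,d\mu\leq v(E,F)\leq\|T\|^p\mu(F).
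\end{equation}
Let $w(\pi)=\sum_{E\in\pi}v(E,E)$. Suppose that $\rho$ refines $\pi$, and let $\Gamma$ be the set of ordered pairs $(E,F)$ of distinct members of $\rho$ which lie in the same member of $\pi$. Then
$$
g_\pi-g_\rho=\sum_{(E,F)\in\Gamma}\one_E\cdot T(\one_F).
$$
By \eqref{E:variation} and the additivity of $v$,
$$
\|g_\pi-g_\rho\|_p^p\leq\sum_{(E,F)\in\Gamma}v(E,F)=w(\pi)-w(\rho).
$$
Hence the nonnegative net $(w(\pi))$ is decreasing, and so it converges. The same inequality then shows that $(g_\pi)$ is Cauchy in $L_p(\mu)$. Let $\Delta(T)$ be its limit. Clearly, $\Delta$ is linear and $\Delta(I)=\one$.

Let $A\in\Sigma$. If $\pi$ refines $\{A,S\setminus A\}$, then \eqref{E:variation} gives that
$$
\int_A|g_\pi|^p\,d\mu=\sum_{E\in\pi,\ E\subseteq A}\int_E|T(\one_E)|^p\,d\mu\leq\|T\|^p\mu(A).
$$
Passing to the limit, $\int_A|\Delta(T)|^p\,d\mu\leq\|T\|^p\mu(A)$ for all $A\in\Sigma$. Therefore, $|\Delta(T)|\leq\|T\|$ almost everywhere.
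\end{proof}

\begin{thm}\label{T:notprime}
If $\mu$ is a probability measure, then $L_p(\mu)$ is not thin. In particular, $Z_p$ is not isomorphic to $L_p$, and $L_p$ is not prime.
\end{thm}

\begin{proof}
Suppose that $I=\sum_{j=1}^mT_j$ on $L_p(\mu)$. By Lemma \ref{L:diagonal} and the triangle inequality in $L_\infty(\mu)$,
$$
1=\|\Delta(I)\|_\infty\leq\sum_{j=1}^m\|\Delta(T_j)\|_\infty\leq\sum_{j=1}^m\|T_j\| .
$$
Thus, $L_p(\mu)$ is not thin. On the other hand, Theorem \ref{T:thin} gives that $Z_p$ is a thin, infinite dimensional, complemented subspace of $L_p$.
\end{proof}

\section{Complemented lattices}\label{S:lattice}

In this section we prove that no nonzero lattice is complemented in $Z_p$. A {\em quasi-Banach lattice} is a vector lattice with a complete quasi-norm such that $|x|\leq|y|$ implies $\|x\|\leq\|y\|$. We will use Khintchine's inequality in the following form. There is a constant $A_p>0$ such that
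\begin{equation}\label{E:khintchine}
A_p\Big\|\Big(\sum_{i=1}^n|g_i|^2\Big)^{1/2}\Big\|_p\leq\max_{\vp_i=\pm1}\Big\|\sum_{i=1}^n\vp_ig_i\Big\|_p\qquad\textrm{for all }g_1,\dots,g_n\in L_p .
\end{equation}
Our first lemma adapts the arguments for the uniqueness of the unconditional basis, due to Lindenstrauss and Pe\l czy\'nski for $\ell_1$ \cite{LP} and to Kalton for $\ell_p$ with $p<1$ \cite{K77}.

\begin{lem}\label{L:lower}
For all $K\geq1$ there exists $C=C(p,K)$ with the following property. If $S_1,\dots,S_n$ are projections on $L_p$ such that $\|\sum_{i=1}^n\vp_iS_i\|\leq K$ for all choices of signs, then
$$
\sum_{i=1}^n\|S_if\|_p^p\leq C\|f\|_p^p\qquad\textrm{for all }f\in L_p .
$$
\end{lem}

\begin{proof}
For $r>0$, we write $|a|_r$ for the $\ell_r$ quasi-norm of $a\in\R^n$. Let $C_r$ be the least constant such that
$$
\int_0^1\big|(S_if)_{i=1}^n\big|_r^p\leq C_r\|f\|_p^p\qquad\textrm{for all }f\in L_p .
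$$
By \eqref{E:khintchine}, $C_2\leq(K/A_p)^p$. We claim that $C_s\leq C_r^2$ whenever $s\geq\max(r/2,p)$.

Let $g=(g_i)_{i=1}^n=\sum_k\one_{F_k}a_k$ be a simple function, where the sets $F_k$ are disjoint and $a_k=(a_{k,i})_{i=1}^n\in\R^n$. As $s\geq p$, the function $|\cdot|_s^p$ is subadditive. As $2s\geq r$, the Cauchy--Schwarz inequality gives that $|(a_ib_i)_{i=1}^n|_s\leq|a|_r|b|_r$ for $a,b\in\R^n$. Hence,
\begin{align*}
\int_0^1\big|(S_ig_i)_{i=1}^n\big|_s^p
&\leq\sum_k\int_0^1\big|(a_{k,i}S_i\one_{F_k})_{i=1}^n\big|_s^p\\
&\leq\sum_k|a_k|_r^p\int_0^1\big|(S_i\one_{F_k})_{i=1}^n\big|_r^p\\
&\leq C_r\sum_k|a_k|_r^p\,\|\one_{F_k}\|_p^p=C_r\int_0^1|g|_r^p .
\end{align*}
By density, this inequality holds for all $g_1,\dots,g_n\in L_p$. We take $g_i=S_if$ and use that $S_i^2=S_i$ to obtain the claim.

Starting at $r=2$ and repeatedly replacing $r$ with $\max(r/2,p)$, we reach $p$ after a number of steps which depends only on $p$. Thus $C_p$ is bounded in terms of $p$ and $K$, as required.
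\end{proof}

We recall two standard facts about vector lattices.
\begin{enumerate}[(a)]
\item If every order bounded disjoint sequence in a quasi-Banach lattice $E$ converges to $0$, then $E$ is Dedekind complete, and every increasing order bounded sequence converges to its supremum \cite[Chapter 3]{AB}.
\item (Freudenthal's theorem \cite{LZ}.) Let $E$ be a Dedekind complete vector lattice, and suppose that $|x|\leq ne$ for some $n\in\N$. For all $\delta>0$ there is a linear combination $y$ of vectors $Be$, with $B$ a band projection, such that $|x-y|\leq\delta e$.
\end{enumerate}

\begin{thm}\label{T:lattice}
Let $E$ be a nonzero quasi-Banach lattice which is isomorphic to a complemented subspace of $L_p$. Then $E$ is not thin. Consequently, no nonzero complemented subspace of $Z_p$ is isomorphic to a quasi-Banach lattice.
\end{thm}

\begin{proof}
Let $J:E\rightarrow L_p$ and $Q:L_p\rightarrow E$ be operators with $QJ=I$. We will find a complemented copy of some $L_p(\mu)$ in $E$.

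Let $(x_n)$ be a disjoint sequence in $E$ with $|x_n|\leq x$ for all $n$. Then $|\sum_{n\leq N}\vp_nx_n|\leq x$ for all $N$ and all signs. By \eqref{E:khintchine} and monotone convergence, $(\sum_n|Jx_n|^2)^{1/2}\in L_p$. Dominated convergence now gives that $Jx_n\rightarrow0$, and hence $x_n=QJx_n\rightarrow0$. Thus, (a) applies to $E$.

Let $\mathcal B$ be the Boolean algebra of band projections on $E$. For $x\in E$ we define
$$
\nu(x)=\sup\sum_{i=1}^n\|JB_ix\|_p^p ,
$$
where the supremum is over all finite families of pairwise disjoint $B_i\in\mathcal B$ with $\sum_iB_i=I$. For each such family, the operators $S_i=JB_iQ$ are projections on $L_p$. We have that $\|\sum_i\vp_iS_i\|\leq\|J\|\|Q\|$, because $\sum_i\vp_iB_i$ preserves the modulus. Applying Lemma \ref{L:lower} to $f=Jx$ gives a constant $C$ such that
\begin{equation}\label{E:nu}
\|Jx\|_p^p\leq\nu(x)\leq C\|Jx\|_p^p\qquad\textrm{for all }x\in E .
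\end{equation}
The sums which define $\nu(x)$ increase when the family is refined. It follows that
\begin{equation}\label{E:additive}
\nu(x)=\nu(Bx)+\nu(x-Bx)\qquad\textrm{for all }x\in E\textrm{ and }B\in\mathcal B .
\end{equation}

Choose a positive $e\in E$ with $\nu(e)=1$. By \eqref{E:additive}, $\mu(B)=\nu(Be)$ is a finitely additive probability on $\mathcal B$. We identify $\mathcal B$ with the algebra of clopen subsets of its Stone space. By compactness, $\mu$ is countably additive on this algebra, and so it extends to a probability measure on the generated $\sigma$-algebra. If $B_1,\dots,B_n\in\mathcal B$ are pairwise disjoint, then \eqref{E:additive} gives that
$$
\nu\Big(\sum_{i=1}^na_iB_ie\Big)=\sum_{i=1}^n|a_i|^p\mu(B_i)\qquad\textrm{for all scalars }a_1,\dots,a_n.
$$
By \eqref{E:nu}, the map $\one_B\mapsto Be$ therefore extends to an isomorphism of $L_p(\mu)$ onto the closed span $E_0$ of $\{Be:B\in\mathcal B\}$.

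Let $E_1$ be the band generated by $e$. As $E$ is Dedekind complete, $E_1$ is the range of a band projection. In particular, $E_1$ is closed and complemented, and $E_0\subseteq E_1$. Conversely, let $x\in E_1$ be positive. Then $x\wedge ne\in E_0$ for all $n$ by (b). This sequence increases to $x$, and so it converges to $x$ by (a). Thus, $E_0=E_1$.

We have shown that $E$ has a complemented subspace isomorphic to $L_p(\mu)$. By Theorem \ref{T:notprime}, $E$ is not thin. The last claim follows because every complemented subspace of $Z_p$ is thin and is complemented in $L_p$.
\end{proof}

\section{Classifying the complemented subspaces}\label{S:class}

We now combine our construction with Theorem \ref{T:Kalton}. The following result, together with Theorems \ref{T:thin} and \ref{T:lattice}, completes the proof of Theorem \ref{T:main}.

\begin{thm}\label{T:class}
Let $W$ be a nonzero complemented subspace of $L_p$. The following are equivalent:
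\begin{enumerate}[(i)]
\item $W$ is not isomorphic to $L_p$.
\item $W$ is isomorphic to $Z_p$.
\item $W$ is thin.
\item There is no nonzero continuous linear functional on $\cL(W)$.
\item $W$ is not isomorphic to a quasi-Banach lattice.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{T:notprime}, $Z_p$ is a nonzero complemented subspace of $L_p$ which is not isomorphic to $L_p$. Hence (i)$\Rightarrow$(ii) follows from Theorem \ref{T:Kalton}. The implication (ii)$\Rightarrow$(iii) follows from Theorem \ref{T:thin}, (iii)$\Rightarrow$(v) follows from Theorem \ref{T:lattice}, and (v)$\Rightarrow$(i) is clear.

For (iii)$\Rightarrow$(iv), let $\phi$ be a continuous linear functional on $\cL(W)$ and let $A\in\cL(W)$. If $I=\sum_jT_j$ and $\sum_j\|T_j\|<\vp$, then
$$
|\phi(A)|\leq\sum_j|\phi(AT_j)|\leq\vp\|\phi\|\|A\| .
$$
As $\vp>0$ is arbitrary, $\phi=0$.

For (iv)$\Rightarrow$(i), Lemma \ref{L:diagonal} gives that $T\mapsto\int_0^1\Delta(T)$ is a continuous linear functional on $\cL(L_p)$ which takes the value $1$ at the identity. Thus (iv) fails for every space isomorphic to $L_p$.
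\end{proof}

If $\mu$ is a measure, then an operator $T$ on $Z_p$ acts pointwise on the space $L_p(\mu;Z_p)$ of $Z_p$-valued functions, with norm at most $\|T\|$. Hence $L_p(\mu;Z_p)$ is thin. In the same way, it is complemented in $L_p(\mu;L_p)$. We conclude with two consequences of this observation and of Theorem \ref{T:class}.

\begin{cor}
The space $Z_p$ is prime, and it is isomorphic to both $\ell_p(Z_p)$ and $L_p([0,1];Z_p)$.
\end{cor}

\begin{proof}
The spaces $\ell_p(L_p)$ and $L_p([0,1];L_p)$ are isometric to $L_p$. Thus $\ell_p(Z_p)$, $L_p([0,1];Z_p)$, and every nonzero complemented subspace of $Z_p$ are thin and are isomorphic to complemented subspaces of $L_p$. By Theorem \ref{T:class}, each of them is isomorphic to $Z_p$.
\end{proof}

\begin{cor}
If $\mu$ is any nonatomic probability measure, separable or not, then $L_p(\mu)$ is not prime.
\end{cor}

\begin{proof}
By Maharam's theorem \cite{M}, $L_p(\mu)$ is isometric to a finite or countable $\ell_p$-sum of spaces $L_p([0,1]^\kappa)$ with $\kappa$ infinite. Hence $L_p(\mu)$ is isometric to $L_p(\mu;L_p)$. The latter space has the thin, infinite dimensional, complemented subspace $L_p(\mu;Z_p)$. By Theorem \ref{T:notprime}, this subspace is not isomorphic to $L_p(\mu)$.
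\end{proof}

\end{document}
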